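# The exact Gibbs-non-Gibbs threshold of the fuzzy Potts model on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine at which temperatures the nearest-neighbour fuzzy Potts model on $\mathbb Z^d$ is Gibbs. For every $d\ge2$, every partition of the colours and every Potts state, it is Gibbs if and only if $\beta\le\beta_c(r_*)$, where $r_*$ is the smallest class size different from one. This confirms a conjecture of Häggström and also decides the threshold temperature itself. There the answer is opposite to the mean-field one: the measure is Gibbs even if the hidden system is at a first-order transition. For all finite-range ferromagnetic interactions and all temperatures, including points of phase coexistence, we show that the translation-invariant fuzzy measures are almost Gibbs for one explicit kernel, and that this kernel satisfies the variational principle. Low-temperature interface states are not almost Gibbs.

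## 1 Introduction

The image of a Gibbs measure under a local map need not be Gibbs [EFS93, Fe06]. A basic example is the fuzzy Potts model (fuzzy PM) of Maes and Vande Velde [MV95]. The $q$ colours of the Potts model are divided into classes, and only the class of each spin is observed. The question is where the Gibbs-non-Gibbs (GnG) transition takes place.

The answer is known in mean field [HK04]. Jahnel and Külske [JK17] showed that the mean-field thresholds remain sharp for a Kac interaction on the torus, apart from low-temperature classes of size two. Those classes were treated by Henning, Kraaij and Külske [HKK19]. These results concern limits of conditional probabilities as the range of the interaction diverges. They are motivated by the problem on a fixed lattice, and [JK17] singles out the relation between the two settings as an open challenge.

On $\mathbb Z^d$, Häggström [Ha03] proved the Gibbs property for $\beta<\beta_c(r_*)$ and its failure for large $\beta$. He conjectured that the first bound is sharp and reduced this to percolation of the random-cluster model in a half-space; see also Bálint [Ba10]. The half-space statement is available for $r_*=2$ [Bo05, Se23], for large $r_*$, and from planar duality when $d=2$. Neither [Ha03] nor [Ba10] decides the threshold temperature itself. As for typical configurations, [MV95] proves almost sure quasilocality for classes of equal size, provided that the Potts model is not at a first-order transition.

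Our main result, Theorem 2.6, gives the complete answer for the nearest-neighbour model. Theorem 2.7 shows that for translation-invariant states the Gibbs formalism survives in its almost sure form, with no exceptional temperatures.

### 1.1 Strategy of proof and further results

Given the fuzzy spins, the hidden spins form independent Potts models on the level sets. We work with the single-site kernel obtained from free boundary conditions on these sets. A conditioning on finitely many fuzzy spins cannot create more order than the *free* random-cluster measure has. This is why the threshold belongs to the Gibbs regime, whatever the order of the transition. The necessary input at criticality comes from the infrared bound, as in [ADS15, DC17].

Above the threshold we use Häggström's bad configuration. We know of no published proof of the required half-space percolation for general $r_*$, so we include one. It combines reflection positivity with the variational principle, in the spirit of Biskup and Kotecký [BK06]. Infrared bounds were applied to a related locality question in [DT19].

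For almost sure continuity we lift the fuzzy measure back to the Potts model, choosing a free or a wired boundary condition separately for each class. Every such lift is again a Potts Gibbs measure. The statistics of its finite clusters can be read off from any single class, so they cannot depend on the boundary condition chosen for another class. Hence they depend on none of the choices. This observation replaces the uniqueness assumption of [MV95]. Relative entropy and monotonicity were used for decimated Ising measures in [FLR03], and zero relative entropy between image measures was characterized in [Ve10].

## 2 Model and main results

### 2.1 The Potts model

Let $d\ge2$ and $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Let $J:\mathbb Z^d\to[0,\infty)$ be even and finitely supported, with $J(0)=0$ and $J>0$ on the unit vectors $\pm e_1,\dots,\pm e_d$. Two sites are *neighbours*, and form an edge, if $J_{xy}:=J(x-y)>0$. The *nearest-neighbour model* has $J=1$ on the unit vectors and $J=0$ elsewhere. Kac interactions of any finite range are also included.

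The $q$-state PM at inverse temperature $\beta>0$ has the formal weight
$$\exp\Big(\beta\sum_{\{x,y\}}J_{xy}1_{\sigma_x=\sigma_y}\Big),\qquad \sigma\in\{1,\dots,q\}^{\mathbb Z^d}.$$
Let $\mathcal G$ be its set of Gibbs measures and $\mathcal G_{\rm inv}$ the subset of translation-invariant ones.

For $W\subset\mathbb Z^d$, let $\phi^0_{W,r}$ and $\phi^1_{W,r}$ be the free and wired random-cluster measures on the graph induced by $W$, with cluster weight $r$ and edge parameters $1-e^{-\beta J_{xy}}$. Put
$$\theta^b(\beta,r)=\phi^b_{\mathbb Z^d,r}(0\leftrightarrow\infty),\qquad \beta_c(r)=\inf\{\beta:\theta^1(\beta,r)>0\}.$$

**Definition 2.1.** Let $\nu$ be a probability measure on $\{1,\dots,s\}^{\mathbb Z^d}$ which charges all cylinder sets.

(a) A configuration $\eta$ is **good** if, for all $x$ and $k$,
$$\lim_{n\to\infty}\ \sup\big|\nu(\eta_x=k\,|\,\zeta_A)-\nu(\eta_x=k\,|\,\zeta'_{A'})\big|=0 .$$
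The supremum is over finite sets $A,A'\subset\mathbb Z^d\setminus\{x\}$ containing $\Lambda_n\setminus\{x\}$ and over $\zeta,\zeta'$ which agree with $\eta$ on $\Lambda_n\setminus\{x\}$. Otherwise $\eta$ is **bad**.

(b) We call $\nu$ **Gibbs** if all configurations are good, and **almost Gibbs** if $\nu$-almost all are good.

**Remark.** The fuzzy measures below have uniformly positive single-site conditional probabilities. For them, being Gibbs in this sense is equivalent to being Gibbs for an absolutely summable potential [Fe06].

### 2.2 The fuzzy Potts model

Let $R_1,\dots,R_s$ be a partition of $\{1,\dots,q\}$ with $1<s<q$. Put
$$r_k=|R_k|,\qquad r_*=\min\{r_k:r_k\ge2\}.$$
The map $T$ sends a colour to the index of its class and acts sitewise. The fuzzy PM associated with $\mu\in\mathcal G$ is the image measure $T\mu$. The level sets of a fuzzy configuration are $W_k(\eta)=\{y:\eta_y=k\}$.

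For finite $W$, let $Z_r(W)$ be the partition function of the $r$-state PM on $W$ with free boundary condition, and set
$$w^x_r(W)=\frac{Z_r(W\cup\{x\})}{Z_r(W\setminus\{x\})}.$$
By part (a) of the next proposition, $w^x_r$ extends to infinite sets as an increasing limit. We define
$$\gamma_x(k|\eta)=\frac{w^x_{r_k}(W_k(\eta))}{\sum_{k'=1}^s w^x_{r_{k'}}(W_{k'}(\eta))}.\tag{1}$$
This is the lattice analogue of the kernel representation in [JK17]. A measure is *consistent with* $\gamma$ if, for every $x$, (1) is a version of its conditional law at $x$ given all other sites.

**Proposition 2.2.** Let $N_x$ be the set of neighbours of $x$.

(a) The function $w^x_r$ is increasing in $W$, bounded, and at least $1$. For $r=1$ it is local.

(b) If $N_x\subset\Lambda_n$, then for all $W$,
$$0\le w^x_r(W)-w^x_r(W\cap\Lambda_n)\le C\,\phi^0_{\mathbb Z^d,r}(N_x\leftrightarrow\Lambda_n^c),\qquad C=\sup w^x_r .$$

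(c) Let $D$ be the union of those components of the sets $W_k(\eta)\setminus\{x\}$ which meet $N_x$. Suppose that a finite set $A\not\ni x$ contains $D$ and all neighbours of $D$ except $x$. Then $T\mu(\eta_x=k\,|\,\eta_A)=\gamma_x(k|\eta)$ for every $\mu\in\mathcal G$.

Next we pass from fuzzy measures back to Potts measures. Let $\nu'$ be a translation-invariant measure on fuzzy configurations and let $b\in\{0,1\}^s$. Draw $\eta$ from $\nu'$. Then, independently for each $k$, draw a Potts configuration on $W_k(\eta)$ with colour set $R_k$. Use the free measure if $b_k=0$, and the measure with boundary colour $\min R_k$ if $b_k=1$. We call the resulting law $\mu^b[\nu']$ a *lift* of $\nu'$. It is translation invariant and has image $\nu'$. We write $S(\cdot|\cdot)$ for relative entropy and $h(\cdot|\cdot)$ for its density along the boxes $\Lambda_n$.

**Proposition 2.3.**

(a) For $\mu\in\mathcal G_{\rm inv}$, the density $h(\nu'|T\mu)$ exists and equals $h(\mu^b[\nu']\,|\,\mu)$ for every $b$.

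(b) The free lift $\mu^0[\nu']$ belongs to $\mathcal G$ if and only if $\nu'$ is consistent with $\gamma$.

The threshold is located by two properties of the hidden system. The first is known [DC17, Gr06]; we include its short proof.

**Proposition 2.4.** Consider the nearest-neighbour model and an integer $r\ge2$. Let $\mathbb H=\{x:x_d\ge1\}$.

(a) $\theta^0(\beta_c(r),r)=0$.

(b) If $\beta>\beta_c(r)$, then $\phi^0_{\mathbb H,r}(e_d\leftrightarrow\infty)>0$.

For comparison we recall Häggström's result in our normalization. Here $p_c$ is the threshold of Bernoulli bond percolation on $\mathbb Z^d$.

**Theorem 2.5** ([Ha03])**.** The nearest-neighbour fuzzy PM is Gibbs if $\beta<\beta_c(r_*)$, and non-Gibbs if $\beta>\log\frac{1+(r_*-1)p_c}{1-p_c}$.

Our main result closes the gap.

**Theorem 2.6.** Consider the nearest-neighbour model in dimension $d\ge2$, any partition as above, and any $\mu\in\mathcal G$.

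(i) If $\beta\le\beta_c(r_*)$, then $T\mu$ is Gibbs, and its single-site kernels are given by (1).

(ii) If $\beta>\beta_c(r_*)$, then $T\mu$ is not Gibbs.

The next theorem describes what remains of the Gibbs formalism beyond the threshold.

**Theorem 2.7.** Let $J$ be any interaction as in Section 2.1, let $\beta>0$ and $\mu\in\mathcal G_{\rm inv}$, and put $\nu=T\mu$.

(i) The measure $\nu$ is consistent with $\gamma$, and all kernels $\gamma_x$ are continuous at $\nu$-almost every configuration. In particular, $\nu$ is almost Gibbs.

(ii) For a translation-invariant measure $\nu'$, the following are equivalent:

- $h(\nu'|\nu)=0$;
- $\nu'$ is consistent with $\gamma$;
- $\nu'=T\mu'$ for some $\mu'\in\mathcal G_{\rm inv}$.

Translation invariance cannot be dropped. For the nearest-neighbour model with $d\ge3$ and large $\beta$, and for any two distinct colours $a,a'$, there is an interface state $\mu^{aa'}\in\mathcal G$ [HKZ88]. With probability at least $1/2$, its spins in $\Lambda_1$ equal $a$ on $\{y_d\ge0\}$ and $a'$ on $\{y_d<0\}$.

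**Proposition 2.8.** If $a,a'$ belong to the same class and $\beta$ is large, then $T\mu^{aa'}$ is not almost Gibbs.

**Remarks.** 1) The lattice answer differs from that of [HK04, JK17, HKK19] in two ways. Classes of size two do cause a GnG transition, and the threshold itself lies on the Gibbs side.

2) Let $d=2$, $r_*\ge5$ and $\beta=\beta_c(r_*)$, and fix all fuzzy spins to a class of size $r_*$. The hidden system then has ordered and disordered phases with different energy densities [DGHMT21]. Nevertheless the fuzzy measure is Gibbs. By Proposition 2.2(b), distant fuzzy spins cannot select the ordered phases. So the phase selection step in the mechanism of [EFS93] can fail in a standard model.

3) Theorem 2.7 applies to the lattice Kac-Potts model of any finite range. It is the DLR counterpart of the almost sure statement at the end of [JK17, Section 2].

4) For general $J$, our proof shows that $T\mu$ is Gibbs whenever $\theta^0(\beta,r_*)=0$. We prove the converse only for nearest-neighbour interactions.

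## 3 Proofs

We use the following standard facts [Gr06, HJL02]. Let $\phi^1_{W,r,n}$ be the random-cluster measure on $W\cap\Lambda_n$ in which all vertices with a neighbour in $\Lambda_n^c$ are identified.

**(R1)** Random-cluster measures with $r\ge1$ are positively associated, increasing in $\beta$ and decreasing in $r$. The measure $\phi^0_{W,r}$ is increasing in $W$ and is dominated by $\phi^1_{W,r}$. The configurations under $\phi^0_{W\cap\Lambda_n,r}$ can be coupled to increase to one with law $\phi^0_{W,r}$. Those under $\phi^1_{W,r,n}$ can be coupled to decrease to one with law $\phi^1_{W,r}$. If $W'\cap\Lambda_n=W\cap\Lambda_n$, then the connections between vertices of $\Lambda_n$ under $\phi^0_{W',r}$ are dominated by those under $\phi^1_{W,r,n}$.

**(R2)** Given a Potts Gibbs measure on $W$, open each edge with equal spins independently with probability $1-e^{-\beta J_{xy}}$. This is the Edwards-Sokal coupling. Its bond marginal is dominated by $\phi^1_{W,r}$. Given the bonds, the finite clusters have independent uniform colours. For the free Potts measure, the bond marginal is $\phi^0_{W,r}$ and all clusters have independent uniform colours. For a fixed boundary colour, the bond marginal is $\phi^1_{W,r}$ and all infinite clusters have that colour.

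**(R3)** For a translation-invariant Potts Gibbs measure on $\mathbb Z^d$, there is almost surely at most one infinite cluster *of each colour*. This is the Burton-Keane argument [BuK89]: the required local modification gives a box the colour in question, opens its edges, and closes the edges from it to other colours. The measures $\phi^b_{\mathbb Z^d,r}$ are ergodic and have at most one infinite cluster.

**(R4)** The $r$-state Gibbs measure is unique if and only if $\theta^1(\beta,r)=0$. On $\mathbb Z^d$ and on a slab, the pressure is convex in $\beta$, and the free and wired measures coincide wherever it is differentiable.

We also use the variational principle [Ge11, Chapter 15]. If $\mu\in\mathcal G_{\rm inv}$ and $\mu'$ is translation invariant, then $h(\mu'|\mu)$ exists. It vanishes if and only if $\mu'$ is an equilibrium state, and this holds if and only if $\mu'\in\mathcal G$.

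### 3.1 Proof of Proposition 2.2

We may assume that $x\notin W$. Let $\pi$ be the partition of $W\cap N_x$ into clusters, and define
$$g_r(\pi)=r\prod_{B\in\pi}\Big(1+\frac{v_B}{r}\Big),\qquad v_B=\exp\Big(\beta\sum_{y\in B}J_{xy}\Big)-1 .$$
For finite $W$, summing over the spin at $x$ and using (R2) gives
$$w_r^x(W)=\phi^0_{W,r}[g_r(\pi)].\tag{2}$$

**Part (a):** Adding a block to $\pi$ increases $g_r$. Merging two blocks $B,B'$ replaces $(1+v_B/r)(1+v_{B'}/r)$ by $1+(v_B+v_{B'}+v_Bv_{B'})/r$. This is an increase by $v_Bv_{B'}(r^{-1}-r^{-2})$, which is nonnegative and vanishes for $r=1$. Now (a) follows from (R1), and (2) extends to infinite $W$.

**Part (b):** It suffices to treat finite $W$. Let $\mathcal K$ be the union of the clusters which meet $W\setminus\Lambda_n$. Given $\mathcal K$, the remaining bonds have law $\phi^0_{W\setminus\mathcal K,r}$. If $\mathcal K\cap N_x=\emptyset$, the conditional mean of $g_r(\pi)$ is therefore
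$$w^x_r(W\setminus\mathcal K)\le w^x_r(W\cap\Lambda_n).$$
The event $\mathcal K\cap N_x\ne\emptyset$ has probability at most $\phi^0_{\mathbb Z^d,r}(N_x\leftrightarrow\Lambda_n^c)$. On it, the conditional mean is at most $\sup w^x_r$, since it is bounded by $g_r$ of the one-block partition of $N_x$, which is the value of $w_r^x$ for fully connected neighbours. (We take this value as the constant $C$ below.)

**Part (c):** Condition also on all Potts spins outside $D\cup\{x\}$. Put $D_k=D\cap W_k(\eta)$. A neighbour of $D_k$ outside $D\cup\{x\}$ has a class different from $k$, so it does not interact with $D_k$. The weight of $\{\eta_x=k\}$ is thus proportional to
$$Z_{r_k}(D_k\cup\{x\})\prod_{k'\ne k}Z_{r_{k'}}(D_{k'}).$$
This is proportional to $w^x_{r_k}(D_k)=w^x_{r_k}(W_k(\eta))$. $\Box$

In part (b), the constant may accordingly be read throughout as $C=\max_\pi g_r(\pi)$. Only its finiteness is used.

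### 3.2 Proof of Proposition 2.3

**Part (a):** Let $\Lambda=\Lambda_n$ and write $\mu^b=\mu^b[\nu']$. Spins of different classes do not interact. Hence, under both $\mu$ and $\mu^b$, the conditional law of $\sigma_\Lambda$ given $T\sigma_\Lambda=\eta_\Lambda$ is a mixture of finite-volume Potts measures with various boundary conditions, each conditioned on $T\sigma_\Lambda=\eta_\Lambda$. Any two of these conditioned measures have a density ratio of at most $e^{Cn^{d-1}}$. The chain rule gives
$$0\le S(\mu^b_\Lambda|\mu_\Lambda)-S(\nu'_\Lambda|(T\mu)_\Lambda)\le Cn^{d-1}.$$
Divide by $|\Lambda|$ and let $n\to\infty$.

**Part (b):** Fix $x$. Let $\lambda_\eta$ be the product over $k$ of the free Potts measures on $W_k(\eta)\setminus\{x\}$, and put
$$u_a(\sigma)=\exp\Big(\beta\sum_yJ_{xy}1_{\sigma_y=a}\Big),\qquad w_k=w^x_{r_k}(W_k(\eta)).$$
Passing to the limit from finite volume shows that $w_k=\sum_{a\in R_k}\lambda_\eta(u_a)$. It also shows that, for $a\in R_k$,
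$$\mu^0[\nu'](\sigma_x=a,\,d\sigma_{x^c})=\int\nu'(d\eta_{x^c})\,\frac{\nu'(\eta_x=k\,|\,\eta_{x^c})}{w_k}\,u_a(\sigma)\,\lambda_\eta(d\sigma_{x^c}).$$
Since $\eta_{x^c}$ is a function of $\sigma_{x^c}$, the conditional probability of $\sigma_x=a$ is proportional to $u_a(\sigma)\,\nu'(\eta_x=k|\eta_{x^c})/w_k$. This is the Potts kernel exactly when the last quotient is independent of $k$, that is, when $\nu'$ has the kernel $\gamma_x$. The single-site DLR equations characterize $\mathcal G$ [Ge11, Theorem 1.33]. $\Box$

### 3.3 Proof of Theorem 2.7

**Part (ii):** If $\nu'=T\mu'$ with $\mu'\in\mathcal G_{\rm inv}$, then $h(\nu'|\nu)\le h(\mu'|\mu)=0$. By Proposition 2.3(a), $h(\nu'|\nu)=0$ holds if and only if $\mu^0[\nu']\in\mathcal G$. By Proposition 2.3(b), this is equivalent to consistency with $\gamma$. It also implies that $\nu'$ is the image of an element of $\mathcal G_{\rm inv}$.

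**Part (i):** Consistency follows from part (ii). By Proposition 2.3(a), all $2^s$ lifts of $\nu$ belong to $\mathcal G_{\rm inv}$. Let $\mathbb P^b$ be the Edwards-Sokal coupling of $\mu^b[\nu]$. Given $\eta$, its bonds on $W_k=W_k(\eta)$ have law $\phi^{b_k}_{W_k,r_k}$, and edges between different classes are closed.

**Step 1: Finite clusters.** For $y,z\in\mathbb Z^d$, possibly equal, let $E_{yz}$ be the event that the cluster of $y$ is finite and contains $z$. Under $\mathbb P^b$ a finite cluster has a uniform colour in $\{1,\dots,q\}$. Hence, for every $k$,
$$\frac{r_k}{q}\,\mathbb P^b(E_{yz})=\mathbb P^b(E_{yz},\,\eta_y=k)=\int\nu(d\eta)\,1_{\eta_y=k}\,\phi^{b_k}_{W_k,r_k}(E_{yz}).$$
The right side depends on $b$ only through $b_k$. So $\mathbb P^b(E_{yz})$ is a function of $b_1$ alone, and also a function of $b_2$ alone. It is therefore constant in $b$, and
$$\int\nu(d\eta)\,1_{\eta_y=k}\,\big[\phi^0_{W_k,r_k}(E_{yz})-\phi^1_{W_k,r_k}(E_{yz})\big]=0.\tag{3}$$

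For each $\eta$ and $k$, couple $\omega^0\le\omega^1$ with laws $\phi^0_{W_k,r_k}$ and $\phi^1_{W_k,r_k}$. For $y=z$ the integrand in (3) is nonnegative, so it vanishes almost everywhere. Thus, for $\nu$-almost every $\eta$, the same vertices lie in infinite clusters of $\omega^0$ and of $\omega^1$.

For such $\eta$, the event $E_{yz}$ for $\omega^0$ almost surely implies $E_{yz}$ for $\omega^1$. Hence the integrand in (3) is nonpositive for all $y,z$, and again it vanishes. So $\omega^0$ and $\omega^1$ have the same finite clusters, as vertex sets.

**Step 2: Infinite clusters.** In the free lift, two infinite clusters in $W_k$ would receive the same colour with probability $1/r_k$. By (R3), $\omega^0$ therefore has at most one infinite cluster, for $\nu$-almost every $\eta$. Together with Step 1, this shows that $\omega^0$ and $\omega^1$ induce the same partition of $W_k$, and that it has at most one infinite block.

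**Step 3: Continuity.** Fix such an $\eta$, a class $k$ and a site $x$ with $\eta_x\ne k$. Write $W=W_k$ and $r=r_k$. If $W'\cap\Lambda_n=W\cap\Lambda_n$ and $n$ is large, then (2) and (R1) give
$$\phi^0_{W\cap\Lambda_n,r}[g_r(\pi)]\le w_r^x(W')\le\phi^1_{W,r,n}[g_r(\pi)].$$
In the monotone couplings, the partition on the left converges to that of $\omega^0$. The partition on the right converges to that of $\omega^1$, with all infinite clusters counted as one. By Step 2 the two bounds have the same limit, so $w^x_r$ is continuous at $W$.

The restriction $\eta_x\ne k$ can be removed. Indeed, $w^x_r(W_k)$ does not depend on $\eta_x$, and changing $\eta_x$ preserves $\nu$-null sets because the kernels are uniformly positive. Thus all $\gamma_x$ are continuous at $\nu$-almost every $\eta$.

Finally, the conditional probabilities in Definition 2.1 are averages of $\gamma_x$ over cylinder sets. So every such $\eta$ is good. $\Box$

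### 3.4 Proof of Proposition 2.4

**The case $d=2$.** The critical point is the self-dual point [BD12], at which the free measure does not percolate [Gr06, Theorem 6.17]. This gives (a).

For $\beta>\beta_c(r)$ the dual model is subcritical. By [DRT19, Theorem 1.2], its probability of connecting the centre of a box of radius $n$ to the boundary is at most $e^{-cn}$, even with wired boundary condition.

Suppose that all clusters in $\mathbb H$ meeting $\{0\}\times[1,n_0]$ are finite. Then a dual path crosses the vertical axis at some height $n\ge n_0$ and reaches the boundary of $\mathbb H$. The probability of this is at most $C\sum_{n\ge n_0}e^{-cn}$, which is less than $1$ for large $n_0$. Opening the segment and using positive association proves (b).

**The case $d\ge3$.** Below, $n,\ell,L$ are powers of two and $B_n=[0,n)^d$. Let $P_L$ be the $r$-state Potts measure on $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$. Let $m_A\in\mathbb R^r$ be the vector of colour frequencies in $A$, and let $|\cdot|$ be the maximum norm.

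We use Gaussian domination [FSS76]: for every colour $a$ and every antisymmetric function $j$ on the edges,
$$P_L\Big[\exp\sum_{\{x,y\}}j_{xy}\big(1_{\sigma_x=a}-1_{\sigma_y=a}\big)\Big]\le\exp\Big(\frac1{2\beta}\sum_{\{x,y\}}j_{xy}^2\Big).\tag{4}$$

**Step 1: An oscillation estimate.** Let $n\le L/8$. Let $A,A'\subset\Lambda_{2n}$ be boxes, each having at least $d-1$ sides with at least $n$ points. Let $X$ be a translate of the sublattice $n\mathbb T_L$. We claim that every probability measure $Q$ with $S(Q|P_L)\le\kappa|X|$ satisfies
$$\frac1{|X|}\sum_{x\in X}Q\,|m_{x+A}-m_{x+A'}|\le C(1+\kappa)\,n^{1-d/2}.\tag{5}$$
The constant $C$ depends only on $d$, $r$ and a positive lower bound for $\beta$.

Transport the uniform distribution on $A$ to that on $\Lambda_{2n}$ one coordinate at a time, starting with the shortest side. Each line carries mass at most $n^{1-d}$. Doing the same for $A'$, we can write $G_x:=m_{x+A}(a)-m_{x+A'}(a)$ as the sum in the exponent on the left of (4), with $j$ supported in $x+\Lambda_{2n}$ and $|j|\le2n^{1-d}$.

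The boxes $x+\Lambda_{2n}$, $x\in X$, have bounded overlap. So for any signs $\varepsilon_x$, the sum $\sum_x\varepsilon_xG_x$ has such a representation with
$$\sum j^2\le CL^dn^{2-2d}=C|X|n^{2-d}.$$
Take $t=n^{d/2-1}$ and sum (4) over the $2^{|X|}$ choices of signs. This gives
$$P_L\Big[\exp\Big(t\sum_{x\in X}|G_x|\Big)\Big]\le e^{C|X|}.$$
The entropy inequality $Q[f]\le S(Q|P_L)+\log P_L[e^f]$, summed over the colours $a$, proves (5).

**Step 2: Proof of (a).** For $\beta<\beta_c(r)$, the measures $P_L$ converge to the unique Gibbs measure $\mu$. Under $\mu$, $m_{B_n}$ converges in $L^2$ to the equidistribution $\mathrm{eq}$. Apply (5) with $Q=P_L$ and $(A,A')=(B_n,B_{2n})$, let $L\to\infty$, and sum over dyadic scales. We obtain $\mu|m_{B_n}-\mathrm{eq}|\le Cn^{1-d/2}$. Therefore
$$\Big(1-\frac1r\Big)n^{-2d}\sum_{x,y\in B_n}\phi^0_{\mathbb Z^d,r}(x\leftrightarrow y)=\mu\|m_{B_n}-\mathrm{eq}\|_2^2\le Cn^{1-d/2}.$$
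Free connection probabilities are left-continuous in $\beta$, being suprema of increasing continuous functions. So the bound also holds at $\beta_c(r)$. There, by positive association and (R3), each summand is at least $\theta^0(\beta_c(r),r)^2$. Letting $n\to\infty$ proves (a).

**Step 3: Defective blocks on the torus.** For (b), choose $\beta'\in(\beta_c(r),\beta)$ at which the pressure $\psi$ is differentiable. We work at $\beta'$ until the end of Step 5, and put $\theta=\theta^1(\beta',r)>0$.

All translation-invariant Gibbs measures $\mu$ at $\beta'$ have the same energy density. Their bond marginals are dominated by $\phi^1_{\mathbb Z^d,r}$ and have the same edge density, so they equal $\phi^1_{\mathbb Z^d,r}$. Let $E_n$ be the event that some colour has a frequency in $B_n$ exceeding all others by more than $\theta/2$. The infinite cluster is unique and has density $\theta$, and the finite clusters are coloured independently and uniformly. Hence
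$$\mu(E_n)\to1\quad\text{for every translation-invariant Gibbs measure }\mu.\tag{6}$$

A *block* is a cube $\ell z+[0,\ell]^d$ with $z\in\mathbb Z^d$, so adjacent blocks share a face. Call a block *ordered* if one and the same colour is strictly the most frequent on each of its $2d$ faces. Call it *defective* otherwise. Put
$$\mathfrak z(\ell)=\limsup_{L\to\infty}P_L(\text{all blocks are defective})^{(\ell/L)^d}.$$
We claim that $\mathfrak z(\ell)\to0$ as $\ell\to\infty$.

Suppose not. Then there are $\kappa<\infty$ and sequences $\ell\to\infty$, $L\ge8\ell$, such that $Q=P_L(\,\cdot\,|\text{all blocks are defective})$ satisfies $S(Q|P_L)\le\kappa(L/\ell)^d$. Thus (5) applies at every dyadic scale up to $\ell$.

At each scale $n'$ with $n\le n'<\ell$, use (5) for $(B_{n'},B_{2n'})$ and average over the translates $X$. At scale $\ell$, use it with $X=\ell\mathbb T_L$, with $A=v+B_\ell$ for $v\in B_\ell$, and with $A'$ a face of $[0,\ell]^d$. Summing these bounds gives
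$$L^{-d}\sum_{x\in\mathbb T_L}Q\Big[\max_F|m_{x+B_n}-m_F|\Big]\le C(1+\kappa)n^{1-d/2},$$
where $F$ runs over the faces of the block $\ell\lfloor x/\ell\rfloor+[0,\ell]^d$.

This block is defective. So the maximum is at least $\theta/4$ whenever the translate of $E_n$ by $x$ occurs. The average $\bar Q$ of $Q$ over all translations therefore satisfies
$$\bar Q(E_n)\le C(1+\kappa)\,\theta^{-1}n^{1-d/2}.\tag{7}$$

Let $\mu$ be a subsequential local limit of $\bar Q$. By convexity, $S(\bar Q|P_L)\le\kappa L^d\ell^{-d}=o(L^d)$. By subadditivity, the entropy per site of $\bar Q$ is at most that of its marginal on $B_n$. Passing to the limit and then letting $n\to\infty$ shows that $\mu$ attains the pressure in the variational principle. So $\mu$ is a translation-invariant Gibbs measure. It inherits (7) for every $n$, which contradicts (6). This proves the claim.

**Step 4: Defective blocks in a slab.** Let $P_{L,M}$ and $Z_{L,M}$ be the Potts measure and partition function on $(\mathbb Z/L\mathbb Z)^{d-1}\times[0,M]$, with free boundary condition at the top and bottom. The limit $\psi_M=\lim_LL^{1-d}\log Z_{L,M}$ exists, and $\psi_M/M\to\psi$. So for every $\ell\ge2$ there is a multiple $2u$ of $\ell$ with
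$$\psi_{2u+\ell}-\psi_{2u}\ge\ell\psi-\ell^{1-d}.\tag{8}$$
Put $M=2u+\ell$. Consider the $N=(L/\ell)^{d-1}$ *central* blocks, which lie between heights $u$ and $u+\ell$. Let $\mathcal D$ be the event that all of them are defective.

For a configuration $\xi$ of one layer, let $f(\xi)$ be the total weight of the configurations on heights $[0,u]$ with top layer $\xi$. Here the edges within the top layer carry coupling $\beta'/2$. Let $K(\xi,\xi')$ be the total weight of the configurations on heights $[0,\ell]$ with end layers $\xi,\xi'$ and with all blocks defective. Here the edges within both end layers carry coupling $\beta'/2$.

The matrix $K$ is symmetric, because being defective is invariant under reflections. With $Z_L$ the partition function on $\mathbb T_L$, we have
$$\langle f,f\rangle=Z_{L,2u},\qquad\langle f,Kf\rangle=Z_{L,M}P_{L,M}(\mathcal D),$$
$$\operatorname{Tr}K^{L/\ell}=Z_L\,P_L(\text{all blocks are defective}).$$
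Since $L/\ell$ is even, $\|K\|^{L/\ell}\le\operatorname{Tr}K^{L/\ell}$. Using (8), we get
$$\limsup_{L\to\infty}P_{L,M}(\mathcal D)^{1/N}\le\mathfrak z(\ell)\exp\big(\ell^{d-1}(\ell\psi+\psi_{2u}-\psi_{2u+\ell})\big)\le e\,\mathfrak z(\ell).$$

Regard each vertical line as a single spin. Then $P_{L,M}$ is a nearest-neighbour model on a $(d-1)$-dimensional torus, and it is reflection positive for reflections through sites. The chessboard estimate [Bi09, Theorem 5.8] says that any $i$ given central blocks are all defective with probability at most $P_{L,M}(\mathcal D)^{i/N}$. By Step 3, for any $\varepsilon>0$ we can choose $\ell$ and $M$ so that this is at most $\varepsilon^i$ for all large $L$.

**Step 5: Proof of (b).** Since $d-1\ge2$, the central blocks contain a square array indexed by $\{0,\dots,D\}^2$, for any $D$ and large $L$. Suppose that the corners $(0,0)$ and $(D,0)$ are not joined by a chain of adjacent ordered blocks. Then a $*$-connected path of defective blocks joins the bottom side to one of the other three sides. Such a path with $i$ blocks has at most $2i$ possible starting points. The probability of this event is thus at most $\sum_{i\ge1}2i\,8^i\varepsilon^i$, which is at most $1/4$ for small $\varepsilon$.

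Fix faces $F,F'$ of the two corner blocks. Adjacent ordered blocks have the same leading colour. So with probability at least $3/4$, the same colour is strictly the most frequent on $F$ and on $F'$. Given a bond configuration in which $F$ and $F'$ are not connected, their colourings are independent and symmetric, and this has probability at most $1/r\le1/2$. Hence $F$ and $F'$ are connected with probability at least $1/2$.

Compare with wired boundary conditions, and let $L\to\infty$ and then $D\to\infty$. It follows that the wired measure on $\mathbb Z^{d-1}\times[0,M]$ percolates at $\beta'$.

By (R4), the free and wired measures on this slab coincide at some inverse temperature in $(\beta',\beta)$. So the free measure on the slab percolates at $\beta$. A translate of the slab lies in $\mathbb H$, and (R1) gives (b). $\Box$

### 3.5 Proof of Theorem 2.6

**Part (i):** By Proposition 2.4(a), $\theta^0(\beta,r_*)=0$. The rest of this part holds for any $J$.

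By (R1), $\theta^0(\beta,r_k)=0$ whenever $r_k\ge2$. Parts (a) and (b) of Proposition 2.2 then show that every $\gamma_x$ is continuous everywhere.

It remains to see that $\mathcal G$ has only one element. Suppose that $\theta^1(\beta,q)>0$. Choose $k$ with $r_k=r_*$, and let $\nu$ be the image of the Potts state with a boundary colour in $R_k$. By (R2), $\nu(\eta_0=k)>r_k/q$. The free lift of $\nu$ is a Gibbs measure, so its Edwards-Sokal coupling $\mathbb P^0$ satisfies
$$\nu(\eta_0=k)=\frac{r_k}{q}\,\mathbb P^0(0\not\leftrightarrow\infty)+\mathbb P^0(0\leftrightarrow\infty,\ \eta_0=k).$$
The last term is at most $\theta^0(\beta,r_*)=0$ by (R1). This is a contradiction.

By (R4), $\mu$ is therefore the unique Gibbs measure, and it is translation invariant. By Theorem 2.7, $T\mu$ is consistent with $\gamma$. Since $\gamma$ is continuous everywhere, all configurations are good.

**Part (ii):** Choose $k$ with $r_k=r_*=:r$, and any $k'\ne k$. Let $\Pi=\{y:y_d=0\}$, and let $\eta^*$ equal $k'$ on $\Pi$ and $k$ elsewhere. We show that $\eta^*$ is bad at the origin.

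For $n<n'$, consider two extensions of $\eta^*_{\Lambda_n\setminus\{0\}}$:

- $\zeta$ equals $k'$ on $\Lambda_{n+1}\setminus\Lambda_n$ and $k$ on $\Lambda_{n+2}\setminus\Lambda_{n+1}$;
- $\zeta'$ equals $k$ on $\Lambda_{n'}\setminus\Lambda_n$ and $k'$ on $\Lambda_{n'+1}\setminus\Lambda_{n'}$.

Proposition 2.2(c) applies to both. Let $\rho$ and $\rho'$ be the resulting ratios of the conditional probabilities of $k$ and $k'$ at the origin.

The class-$k'$ components adjacent to the origin in $\zeta'$ are contained in those in $\zeta$. So the weight of $k'$ is no larger for $\zeta'$ than for $\zeta$.

The neighbours of the origin in class $k$ are $\pm e_d$. Put $v=e^\beta-1$. In $\zeta$ these neighbours lie in different components, so by (2) the weight of $k$ is $r(1+v/r)^2$. In $\zeta'$ it is
$$r(1+v/r)^2+v^2(1-1/r)\,\phi^0_{V_n\cap\Lambda_{n'},r}(e_d\leftrightarrow-e_d),\qquad V_n=\mathbb Z^d\setminus(\Pi\cap\Lambda_n).$$

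The measure $\phi^0_{V_n,r}$ is $\phi^0_{\mathbb Z^d,r}$ conditioned on finitely many edges being closed. It therefore has at most one infinite cluster. It also dominates the product of the free measures on $\mathbb H$ and $-\mathbb H$. Hence
$$\lim_{n'\to\infty}\phi^0_{V_n\cap\Lambda_{n'},r}(e_d\leftrightarrow-e_d)\ge\phi^0_{\mathbb H,r}(e_d\leftrightarrow\infty)^2,$$
which is positive by Proposition 2.4(b).

So there is $c>0$ such that, for every $n$ and all large $n'$, we have $\rho'\ge(1+c)\rho$. The conditional probabilities are bounded away from zero, so their oscillation at $\eta^*$ does not tend to zero. $\Box$

### 3.6 Proof of Proposition 2.8

Let $a,a'\in R_k$ and $\nu=T\mu^{aa'}$. Let $E$ be the event that $\eta=k$ on $\Lambda_1\setminus\{0\}$.

For large $\beta$, all neighbours of the origin are connected under $\phi^0_{\Lambda_1\setminus\{0\},r_k}$ with probability at least $1/2$. By (2), $w^0_{r_k}(\Lambda_1\setminus\{0\})\ge e^{2d\beta}/2$.

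Take $\eta\in E$ and surround $\eta_{\Lambda_n}$ by a shell of another class. By Proposition 2.2, the conditional probability of $\{\eta_0\ne k\}$ under this conditioning is at most $2qe^{-2d\beta}$. If $\nu$ were almost Gibbs, then martingale convergence would give
$$\nu(\{\eta_0\ne k\}\cap E)\le2qe^{-2d\beta}.$$

On the other hand, with probability at least $1/2$ the event $E$ occurs, and the origin has $2d-1$ neighbours of colour $a$ and one of colour $a'$. The DLR equation at the origin then gives
$$\nu(\{\eta_0\ne k\}\cap E)\ge\frac{1}{2q}e^{-(2d-1)\beta}.$$
The two bounds are incompatible once $e^\beta>4q^2$. $\Box$
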